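\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ent}{Ent}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
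\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}

\begin{document}

\title{Reversible collisions lead to the compressible Navier--Stokes--Fourier equations and their GENERIC structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the compressible Navier--Stokes--Fourier equations, with viscosity and heat conductivity of order one, from a closed system of $N$ Newtonian particles with reversible random collisions. The dimension is $d=2$ or $3$, the interaction range is $N^{-\beta}$ with $0<\beta<1/(2d)$, and the viscosity is any smooth positive function of density and temperature. The convergence is uniform in space and time for as long as the solution is smooth. We also determine the exponential cost of following any smooth path that respects the conservation laws. This cost is the GENERIC action, formed with the physical energy and with the Poisson bracket inherited from the particles.
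\end{abstract}

\tableofcontents

\section{Introduction}

It is widely expected that the equations of non-equilibrium thermodynamics owe their form to the particle systems beneath them. Hamiltonian motion should leave behind a Poisson bracket, reversible noise should leave behind a dissipation potential, and the two should combine into a GENERIC equation~\cite{GO97},
\begin{equation}\label{eq:GENERIC}
\dot z=L(z)\dd E(z)+\partial_\xi\Psi^*\bigl(z,-\tfrac12\dd S(z)\bigr).
\end{equation}
Large deviations give this expectation a precise meaning. For gradient flows this was shown by Mielke, Peletier and Renger~\cite{MPR14}, and for the Vlasov--Fokker--Planck equation by Duong, Peletier and Zimmer~\cite{DPZ13}.

Our starting point is the work of Kraaij, Lazarescu, Maes and Peletier~\cite{KLMP}. They consider a deterministic drift combined with reversible noise, assume a large-deviation principle, and deduce from a fluctuation symmetry that the limit has a weaker form of~\eqref{eq:GENERIC}, which they call pre-GENERIC. A conserved energy and a Poisson structure are then obtained by adjoining an auxiliary variable. Their examples are mean-field systems in a heat bath, for which the large deviations are computed formally.

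Here we carry out this programme, with proofs and without an auxiliary variable, for the standard example of GENERIC, the compressible Navier--Stokes--Fourier system
\begin{equation}\label{eq:NSF}
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P&=\dv\bS,\\
\partial_t\mathsf e+\dv\bigl((\mathsf e+P)u\bigr)&=\dv(\bS u+\kappa\nabla\theta).
\end{aligned}
\end{equation}
For a constant $\bar\Phi\in\bR$ and a positive function $\mu=\mu(\rho,\theta)$, the constitutive laws are
\begin{equation}\label{eq:const}
\begin{aligned}
\mathsf e&=\tfrac12\rho|u|^2+\tfrac d2\rho\theta+\tfrac12\bar\Phi\rho^2,
&\qquad P&=\rho\theta+\tfrac12\bar\Phi\rho^2,\\
\bS&=\mu\bigl(\nabla u+\nabla u^T+(\dv u)\,\mathrm{Id}\bigr),
&\kappa&=\tfrac{d+2}2\mu .
\end{aligned}
\end{equation}
The particles obey Newton's equations with a pair potential of range $\eps=N^{-\beta}$. In addition, pairs at distance of order $\eps$ collide elastically at random times. There is no heat bath, and the dynamics has no velocity cutoff. Our results are the following.
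\begin{enumerate}[A.]
\item\label{it:LLN} The empirical density, momentum and energy converge to the solution of~\eqref{eq:NSF} on every time interval on which that solution is smooth. The convergence is uniform in space and time and has an algebraic rate (Theorem~\ref{thm:LLN}).
\item\label{it:LD} The probability of following any smooth path that respects the conservation laws has an exact exponential rate, given by the action associated with~\eqref{eq:GENERIC} (Theorem~\ref{thm:LD}).
\item\label{it:blocks} Each building block has a microscopic meaning. The functional $E$ is the conserved mechanical energy, $S$ is Boltzmann's $H$-functional, $L$ is the canonical bracket in local equilibrium, and $\Psi^*$ is the limit of the non-quadratic dissipation potential of the collisions (Lemma~\ref{lem:Ham} and Remark~\ref{rem:blocks}).
\end{enumerate}

To our knowledge, neither item~\ref{it:LLN} nor item~\ref{it:LD} was known for a particle system with an algebraically small interaction range. Compressible \emph{Euler} equations have been derived from stochastic particles by Lachowicz and Pulvirenti~\cite{LP90}, from moderately interacting particles by Oelschl\"ager~\cite{Oe91}, and from Hamiltonian systems with weak noise and a modified kinetic energy by Olla, Varadhan and Yau~\cite{OVY93}. The \emph{incompressible} Navier--Stokes equations arise from lattice gases~\cite{EMY96,QY98}, with large-deviation bounds in~\cite{QY98}. Deng, Hani and Ma~\cite{DHM25} obtain both kinds of limit from hard spheres by way of the Boltzmann equation. On that route the compressible viscous terms appear only as vanishing corrections. Mielke, Peletier and Zimmer~\cite{MPZ24} derive a finite-dimensional GENERIC system from a Hamiltonian system coupled to a linear heat bath.

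The physical mechanism that we use is not new. Collisions at a distance go back to Morgenstern~\cite{Mo55}. The closest mathematical work is that of Lachowicz~\cite{La93,La08}, who relates stochastic particles to Navier--Stokes-type systems through a delocalised kinetic equation and its asymptotic expansion. Viscosity generated by transfer between nearby particles is also the principle of dissipative particle dynamics~\cite{Es97,MBE97}. The limiting potential $\Psi^*$ is the one suggested by the fluctuating hydrodynamics of Landau and Lifshitz~\cite{LL59}.

The main difficulty is stability. A particle collides about $\eps^{-2}$ times per unit time, so a direct comparison with a kinetic equation loses a factor that is exponential in a power of $1/\eps$. We use Yau's relative entropy method~\cite{Ya91}, with a product reference measure as in Jabin and Wang~\cite{JW16} and one corrector from a Hilbert expansion as in Caflisch~\cite{Ca80}. The entropy production then still contains a term that is quadratic in the fluctuations and has a coefficient $1/\eps$. We remove it by giving the particles weights that cancel all relevant Fourier modes of the density fluctuation. The weights do not change in a collision, so the error that they introduce can be absorbed by the dissipation. This is in the spirit of Varadhan's non-gradient method~\cite{Va93}, and the construction of the weights is the main new step. The passage to large deviations follows the scheme of Kipnis, Olla and Varadhan~\cite{KOV89}.

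Section~\ref{sec:macro} describes~\eqref{eq:NSF} as a variational evolution. Section~\ref{sec:micro} introduces the particles, states the theorems and treats item~\ref{it:blocks}. Section~\ref{sec:weights} contains the deterministic estimates. Items~\ref{it:LLN} and~\ref{it:LD} are proved in Sections~\ref{sec:LLN} and~\ref{sec:LD}.

The results have the following limitations. The interaction range is mesoscopic, so that each particle has more than $N^{1/2}$ neighbours. The dissipation comes from the noise, and the collision rule fixes the ratios of the transport coefficients. Theorem~\ref{thm:LD} gives matching bounds around smooth paths in a strong norm, and is not a full large-deviation principle in the weak topology.

\section{Fluid dynamics as a variational evolution}\label{sec:macro}

\subsection{The GENERIC structure}

Let $d\in\{2,3\}$ and $\bT^d=\bR^d/\mathbb Z^d$. A \emph{state} is a triple $z=(\rho,m,k)$ of smooth functions on $\bT^d$ with
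\[
m=\rho u,\qquad k=\tfrac12\rho|u|^2+\tfrac d2\rho\theta,\qquad \rho>0,\quad\theta>0,\quad \int\rho=1 .
\]
A cotangent vector is a triple $\xi=(\xi_\rho,\xi_m,\xi_k)$ of smooth functions. We associate with them
\[
M_z(x,v)=\frac{\rho}{(2\pi\theta)^{d/2}}\exp\Bigl(-\frac{|v-u|^2}{2\theta}\Bigr),\qquad
\hat\xi(x,v)=\xi_\rho+\xi_m\cdot v+\tfrac12\xi_k|v|^2,
\]
so that $\ip z\xi=\iint M_z\hat\xi$. Write $\{f,g\}=\nabla_xf\cdot\nabla_vg-\nabla_vf\cdot\nabla_xg$ and $A_\xi=\sym(\nabla\xi_m+u\otimes\nabla\xi_k)$, and define
\begin{gather*}
E(z)=\int\bigl(k+\tfrac12\bar\Phi\rho^2\bigr),\qquad
S(z)=\iint M_z\log M_z,\qquad
\ip{L(z)\xi}{\zeta}=\iint M_z\{\hat\zeta,\hat\xi\},\\
\Psi^*(z,\xi)=\int\Bigl(\mu\theta\bigl(2|A_\xi|^2+(\tr A_\xi)^2\bigr)+\kappa\theta^2|\nabla\xi_k|^2\Bigr).
\end{gather*}
Let $\Psi(z,\cdot)$ be the Legendre transform of $\Psi^*(z,\cdot)$. As in~\cite{KLMP}, the sign is such that $S$ decreases. We have
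\[
\widehat{\dd E}=\bar\Phi\rho+\tfrac12|v|^2,\qquad \widehat{\dd S}=1+\log M_z,
\]
so the last two components of $\dd S$ are $u/\theta$ and $-1/\theta$. The next proposition is classical~\cite{MG80,GO97}.

\begin{proposition}\label{prop:GENERIC}
The operator $L$ is antisymmetric and satisfies the Jacobi identity. The degeneracy conditions $L\dd S=0$ and $\Psi^*(z,\xi+s\,\dd E)=\Psi^*(z,\xi)$, $s\in\bR$, hold. Equation~\eqref{eq:GENERIC} is equivalent to~\eqref{eq:NSF}--\eqref{eq:const}.
\end{proposition}

\begin{proof}
Antisymmetry is clear, and the Jacobi identity is checked in Appendix~\ref{app}. We have $\ip{L\dd S}\zeta=\iint\{\hat\zeta,M_z\}=0$. The potential $\Psi^*$ involves only $\nabla\xi_m$ and $\nabla\xi_k$, which vanish for $\xi=\dd E$. Next,
\begin{equation}\label{eq:LdE}
\ip{L\dd E}{\zeta}=\iint M_z\bigl(v\cdot\nabla_x\hat\zeta-\bar\Phi\nabla\rho\cdot\nabla_v\hat\zeta\bigr),
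\end{equation}
which means that
\[
L\dd E=-\bigl(\dv m,\ \dv(m\otimes u)+\nabla P,\ \dv((k+\rho\theta)u)+\bar\Phi\,m\cdot\nabla\rho\bigr).
\]
Since $A_{\dd S}=\theta^{-1}\sym\nabla u$, we also find $\partial_\xi\Psi^*(z,-\frac12\dd S)=(0,\dv\bS,\dv(\bS u+\kappa\nabla\theta))$. Adding $\bar\Phi\rho$ times the first component of~\eqref{eq:GENERIC} to the third gives~\eqref{eq:NSF}.
\end{proof}

\subsection{The action}

Fix $T>0$. The Lagrangian and the action of the GENERIC system are
\[
\cL(z,\dot z)=\Psi(z,\dot z-L\dd E)+\Psi^*\bigl(z,-\tfrac12\dd S\bigr)+\tfrac12\ip{\dot z}{\dd S},\qquad
I(z)=\int_0^T\cL(z,\dot z)\,\dd t .
\]
The Hamiltonian dual to $\cL$ is $\ip{L\dd E}{\xi}+\cH_2(z,\xi)$, where
\[
\cH_2(z,\xi)=\Psi^*\bigl(z,\xi-\tfrac12\dd S\bigr)-\Psi^*\bigl(z,-\tfrac12\dd S\bigr).
\]
The identity $\cH_2(z,\xi)=\cH_2(z,\dd S-\xi)$ is the fluctuation symmetry of~\cite{KLMP}.

\begin{definition}
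A path of states $z\in C^\infty([0,T]\times\bT^d)$ is \emph{admissible} if $\partial_t\rho+\dv m=0$ and if $\int m$ and $E(z)$ are constant in time.
\end{definition}

\begin{lemma}\label{lem:control}
For each admissible path there is $\xi\in C^\infty([0,T]\times\bT^d)$ such that
\begin{equation}\label{eq:forced}
\dot z=L\dd E+\partial_\xi\cH_2(z,\xi).
\end{equation}
Moreover,
\begin{equation}\label{eq:I}
I(z)=\int_0^T\bigl(\ip{\dot z-L\dd E}{\xi}-\cH_2(z,\xi)\bigr)\dd t=\int_0^T\Psi^*(z,\xi)\,\dd t .
\end{equation}
In particular, $I(z)=0$ if and only if $z$ solves~\eqref{eq:NSF}, and then we may take $\xi=0$.
\end{lemma}

\begin{proof}
The form $\Psi^*$ controls $\|\nabla\xi_k\|_{L^2}^2$, hence $\|\sym\nabla\xi_m\|_{L^2}^2$, and hence $\|\nabla\xi_m\|^2_{L^2}$ by Korn's inequality. So~\eqref{eq:forced} is an elliptic system for $(\xi_m,\xi_k)$ which is coercive on $H^1$ modulo constants. It is solvable if $\dot z-L\dd E$ has vanishing first component and its other components have mean zero. This follows from admissibility, since the mean of the last component equals $\ip{\dot z-L\dd E}{\dd E}=\frac{\dd}{\dd t}E$. By elliptic regularity the solution with mean zero is smooth in $(t,x)$, and we set $\xi_\rho=0$. Since $\Psi^*$ is quadratic, $\Psi(z,\partial_\xi\Psi^*(z,\zeta))=\Psi^*(z,\zeta)$. Taking $\zeta=\xi-\frac12\dd S$, expanding the squares and using $\ip{L\dd E}{\dd S}=0$ gives~\eqref{eq:I}.
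\end{proof}

\section{Microscopic origins of the Navier--Stokes--Fourier system}\label{sec:micro}

\subsection{The particle system}

For a function $K$ on $\bR^d$ we write $K_\eps=\eps^{-d}K(\cdot/\eps)$. The following condition is in force throughout.

\begin{condition}\label{cond}
\leavevmode
\begin{enumerate}[(a)]
\item The collision kernel $K\in C_c^\infty(\bR^d\setminus\{0\})$ is radial and non-negative, and is normalised by $\int K(y)|y|^2\dd y=2d(d+2)$.
\item The potential $\Phi\in C_c^\infty(\bR^d)$ is radial, and $\nabla\Phi(y)=K(y)\varphi(y)\,y/|y|$ for a smooth radial function $\varphi$.
\item The function $J\in C_c^\infty(\bR^d)$ is a radial probability density. The function $\nu$ on $[0,\infty)^2$ is smooth and lies between two positive constants.
\item The range is $\eps=N^{-\beta}$ with $0<\beta<1/(2d)$.
\end{enumerate}
\end{condition}

Part (b) allows any smooth radial potential, attractive or repulsive, whose force is supported in $\{K>0\}$. The macroscopic coefficients will be
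\begin{equation}\label{eq:coeff}
\bar\Phi=\int\Phi,\qquad \mu(\rho,\theta)=\rho^2\nu(\rho,\theta).
\end{equation}
Along a smooth path $(\rho,\theta)$ stays in a compact subset of $(0,\infty)^2$. Every smooth positive viscosity law, for instance a constant one, is therefore covered.

A configuration $X=(x_i,v_i)_{i\le N}\in(\bT^d\times\bR^d)^N$ has the empirical measure $\pi=\frac1N\sum_i\delta_{(x_i,v_i)}$ and the empirical fields
\[
z^N(x)=\frac1N\sum_iJ_\eps(x-x_i)\bigl(1,v_i,\tfrac12|v_i|^2\bigr).
\]
These determine a local density $\rho^N$ and temperature $\theta^N\ge0$, where we set $\theta^N=0$ if $\rho^N=0$.

For two nearby particles $(x,v)$ and $(x_*,v_*)$ we use the coordinates
\[
x=\bar x+\tfrac\eps2y,\qquad x_*=\bar x-\tfrac\eps2y,\qquad n=y/|y|,\qquad w=v\cdot n,\qquad w_*=v_*\cdot n .
\]
A \emph{collision} keeps the positions fixed and exchanges $w$ and $w_*$, as for hard spheres:
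\[
v'=v+(w_*-w)n,\qquad v_*'=v_*-(w_*-w)n .
\]
On any function, a prime denotes evaluation after the collision of the pair under consideration, and a star denotes evaluation at the second particle. For a one-particle function we write $\Delta f=f'+f_*'-f-f_*$. No Laplacian occurs in this paper.

Let $\nu_{ij}$ be the value of $\nu(\rho^N,\theta^N)$ at the midpoint of $x_i$ and $x_j$. The generator of the process is
\begin{equation}\label{eq:gen}
\cA F=\sum_iv_i\cdot\nabla_{x_i}F-\frac1N\sum_{i\ne j}\nabla\Phi_\eps(x_i-x_j)\cdot\nabla_{v_i}F
+\frac1{N\eps^2}\sum_{i<j}K_\eps(x_i-x_j)\,\nu_{ij}\,(F'-F).
\end{equation}
The first two terms generate the flow of the Hamiltonian $H_N=\frac12\sum_i|v_i|^2+\frac1N\sum_{i<j}\Phi_\eps(x_i-x_j)$. A collision is a volume-preserving involution, and it conserves the momentum, angular momentum and energy of the pair. Since $J$ is even, the two particles have equal weight in $z^N(\bar x)$, and so $\nu_{ij}'=\nu_{ij}$. Thus $\cA$ is the sum of a Hamiltonian drift and a noise that is reversible for the Liouville measure, and both conserve $H_N$.

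\subsection{The limit and its large deviations}

Fix $0<\delta<\frac1{30}\min\{1,\beta^{-1}-2d\}$ and set
\[
\Lambda=\eps^{-1-\delta},\qquad R=\eps^{-\delta}.
\]
Let $\Pi$ be the projection onto the Fourier modes $l\in\mathbb Z^d$ with $|l|_\infty\le\Lambda$. For a signed measure $\eta$ on $\bT^d\times\bR^d$ and a multi-index $\alpha$, let $\eta^\alpha$ be the spatial marginal of $v^\alpha\eta$. We measure these moments at a resolution slightly finer than the interaction range:
\begin{equation}\label{eq:norms}
\|\eta\|_p=\Bigl\|\Bigl(\sum_{|\alpha|\le12}|\Pi\eta^\alpha|^2\Bigr)^{1/2}\Bigr\|_{L^p(\bT^d)},
\qquad\text{so that}\quad \|\eta\|_2\le\|\eta\|_\infty\le C\Lambda^{d/2}\|\eta\|_2 .
\end{equation}
The event that the particles follow a path $z$ to precision $r$ is
\[
U_r(z)=\Bigl\{\|\pi_t-M_{z(t)}\|_\infty\le r\ \text{ and }\ \max_i|v_i(t)|\le2R\ \text{ for all }t\in[0,T]\Bigr\}.
\]
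We write $\PR$ for the law of the process~\eqref{eq:gen} when the particles are initially independent with density $M_{z(0)}$.

\begin{theorem}\label{thm:LLN}
Let $z$ be a smooth path of states that solves~\eqref{eq:NSF}--\eqref{eq:const} on $[0,T]$, with the coefficients~\eqref{eq:coeff}. There is $c>0$ such that for all large $N$
\[
\PR\bigl(U_{N^{-c}}(z)\bigr)\ge1-N^{-c}
\qquad\text{and}\qquad
\PR\Bigl(\sup_{[0,T]\times\bT^d}|z^N-z|\le N^{-c}\Bigr)\ge1-N^{-c}.
\]
\end{theorem}

\begin{theorem}\label{thm:LD}
For every admissible path $z$,
\[
\lim_{r\downarrow0}\liminf_{N\to\infty}\frac1N\log\PR\bigl(U_r(z)\bigr)
=\lim_{r\downarrow0}\limsup_{N\to\infty}\frac1N\log\PR\bigl(U_r(z)\bigr)=-I(z).
\]
\end{theorem}

Neither theorem requires $T$ to be small or $z$ to be near equilibrium.

\subsection{Dissipation from fluctuation symmetry}

Before the proofs, we show how $\Psi^*$ arises from the collisions. Because $\Delta\hat\xi$ vanishes when $x=x_*$, we have
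\begin{equation}\label{eq:bracket}
\lim_{\eps\to0}\frac{\Delta\hat\xi}{\eps}=[\xi]:=|y|\Bigl((n\cdot\nabla\xi_m\,n)(w_*-w)+(n\cdot\nabla\xi_k)\frac{w_*^2-w^2}2\Bigr),
\end{equation}
with the coefficients evaluated at $\bar x$. Given a state $z$, put $M=M_z$ and $\bar\nu=\nu(\rho,\theta)(\bar x)$. The large-deviation Hamiltonian of the collisions in local equilibrium is
\[
\cH_2^\eps(z,\xi)=\frac1{2\eps^2}\iint K_\eps(x-x_*)\,\bar\nu\,\bigl(e^{\Delta\hat\xi}-1\bigr)MM_* .
\]

\begin{lemma}\label{lem:Ham}
As $\eps\to0$, $\cH_2^\eps(z,\xi)$ converges to $\cH_2(z,\xi)$. The directional derivatives in $\xi$ converge as well.
\end{lemma}

\begin{proof}
Write $MM_*=\sqrt{MM_*M'M_*'}\,\exp(-\frac12\Delta\widehat{\dd S})$, and average the integrand with its value after the collision. This gives $\cH^\eps_2(z,\xi)=\Psi^*_\eps(z,\xi-\frac12\dd S)-\Psi_\eps^*(z,-\frac12\dd S)$, where
\begin{equation}\label{eq:cosh}
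\Psi_\eps^*(z,\zeta)=\frac1{2\eps^2}\iint K_\eps\,\bar\nu\,\sqrt{MM_*M'M_*'}\,\bigl(\cosh\Delta\hat\zeta-1\bigr).
\end{equation}
We have $|\Delta\hat\zeta|\le C\eps(1+|v|^2+|v_*|^2)$. By dominated convergence, $\Psi^*_\eps$ and its directional derivatives converge to those of
\[
\frac14\int K(y)\,\bar\nu\,[\zeta]^2M(\bar x,v)M(\bar x,v_*)\,\dd\bar x\,\dd y\,\dd v\,\dd v_* .
\]
Put $\tilde w=w-u\cdot n$ and $\tilde w_*=w_*-u\cdot n$. Then
\[
[\zeta]/|y|=(n\cdot A_\zeta n)(\tilde w_*-\tilde w)+(n\cdot\nabla\zeta_k)\tfrac12(\tilde w_*^2-\tilde w^2).
\]
The two velocity factors are centred and uncorrelated, with variances $2\theta$ and $\theta^2$. The spherical averages of $(n\cdot A_\zeta n)^2$ and $(n\cdot\nabla\zeta_k)^2$ are $(2|A_\zeta|^2+(\tr A_\zeta)^2)/(d(d+2))$ and $|\nabla\zeta_k|^2/d$. With the normalisation of $K$, the limit is $\Psi^*(z,\zeta)$.
\end{proof}

\begin{remark}\label{rem:blocks}
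The potential~\eqref{eq:cosh} has the cosh form found in~\cite{KLMP} for the Andersen thermostat. It becomes quadratic because a collision moves energy and momentum only over a distance $\eps$. The other building blocks also come directly from the particles. Under $M_z^{\otimes N}$ the mean of $H_N/N$ tends to $E(z)$, and the entropy of this law relative to the Liouville measure is $NS(z)$. Finally, $N$ times the canonical bracket of the observables $\ip{\hat\zeta}\pi$ and $\ip{\hat\xi}\pi$ is $\ip{\{\hat\zeta,\hat\xi\}}{\pi}$, which equals $\ip{L(z)\xi}\zeta$ when $\pi$ is replaced by $M_z$.
\end{remark}

\section{Local equilibrium and a re-weighting of the particles}\label{sec:weights}

From now on we fix an admissible path $z$ and the field $\xi$ of Lemma~\ref{lem:control}. We write $M=M_{z(t)}$ and $D=\partial_t+v\cdot\nabla_x$, and take $N$ large. Positive constants $c,C$ may depend on $z$, $\delta$ and the data in Condition~\ref{cond}, but not on $N$, $t$ or the configuration. A quantity is \emph{negligible} if it is $O(\eps^j)$ for every $j$.

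\subsection{Symbols}

A \emph{one-particle symbol} is a polynomial in $v$ of degree at most $12$ whose coefficients are functions of $x$. A \emph{pair symbol} is a polynomial in $(v,v_*)$ of degree at most $12$, symmetric in the two particles, whose coefficients are functions of $\bar x$ and of $y$ in the support of $K$. In both cases the coefficients may depend on $t$ and $\eps$, but they and all their spatial derivatives are bounded uniformly in $t$ and $\eps$. A pair symbol is \emph{split} if it is the sum of a term that does not depend on $v$ and a term that does not depend on $v_*$. For example, $[\xi]$ is split.

For a pair function $\mathfrak p$ we set
\[
\cB[\mathfrak p](\eta_1,\eta_2)=\iint K_\eps(x-x_*)\,\mathfrak p\;\eta_1(\dd x\,\dd v)\,\eta_2(\dd x_*\dd v_*),\qquad
\cB[\mathfrak p](\eta)=\cB[\mathfrak p](\eta,\eta).
\]
Since $K$ vanishes near $0$, we have $\cB[\mathfrak p](\pi)=2N^{-2}\sum_{i<j}K_\eps(x_i-x_j)\mathfrak p_{ij}$. We use this notation also when $\mathfrak p_{ij}$ depends on the whole configuration. Let $\Pi_0$ be the projection onto the modes $|l|_\infty\le\Lambda/4$.

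\begin{lemma}\label{lem:Fourier}
Let $\varrho_1,\varrho_2$ be signed measures on $\bT^d$ with total variation at most $\eps^{-C}$.
\begin{enumerate}[(a)]
\item For $\tilde J$ in a bounded subset of $C_c^\infty(\bR^d)$, the function $\tilde J_\eps*(\varrho_1-\Pi\varrho_1)$ is uniformly negligible.
\item If $f(\bar x,y)$ is a coefficient of a pair symbol, then up to a negligible error
\[
\Bigl|\iint K_\eps(x-x_*)f\,\varrho_1(\dd x)\varrho_2(\dd x_*)\Bigr|\le C\|\Pi_0\varrho_1\|_{L^2}\|\Pi_0\varrho_2\|_{L^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the Fourier coefficients of $\tilde J_\eps$ are bounded by $C_j(1+\eps|l|)^{-j}$ for all $j$, and $\eps\Lambda=\eps^{-\delta}$. For (b), the Fourier coefficients of $K_\eps f$ as a function of $(x,x_*)$ are bounded by $C_j(1+|l+l_*|)^{-j}(1+\eps|l-l_*|)^{-j}$. The modes with $|l|_\infty>\Lambda/4$ or $|l_*|_\infty>\Lambda/4$ have a negligible sum. To the remaining modes we apply Young's convolution inequality on $\mathbb Z^d$.
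\end{proof}

\subsection{A corrected local equilibrium}

Let $g_1(t,x,v)$ be a smooth function, to be chosen below, which is a polynomial of degree at most $4$ in $v$ and satisfies $\int g_1M\,\dd v=0$. Let $\chi\in C_c^\infty(\bR^d)$ equal $1$ on the ball of radius $3$. Define
\[
g=Z_t^{-1}M\exp\bigl(\eps^2\chi(v/R)g_1\bigr),\qquad \lambda=\log M+\eps^2g_1-\log Z_t,
\]
where $Z_t$ makes $g$ a probability density. Then $\lambda$ is a polynomial in $v$, and $\lambda=\log g$ for $|v|\le3R$. Since $\eps^2R^4\to0$, we have $g\le CM$ and $|Z_t-1|+|\dot Z_t|\le C\eps^4$, and
\begin{equation}\label{eq:gmom}
g^\alpha=(M+\eps^2g_1M)^\alpha+O(\eps^4)\quad\text{in }C^j(\bT^d),\text{ for all }\alpha\text{ and }j.
\end{equation}
Hence, for each pair symbol $\mathfrak p$, the function
\[
\cK\mathfrak p(x,v)=\iint K_\eps(x-x_*)\,\mathfrak p\,g_*\,\dd x_*\dd v_*
\]
is a one-particle symbol.

The set $\cD=\{|v|^2+|v_*|^2\le8R^2\}$ is invariant under the collision. We introduce forward and backward rates
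\begin{equation}\label{eq:gamma}
\gamma=\bar\nu\,e^{\Delta\hat\xi},\qquad\gamma^\dagger=\bar\nu\,e^{\Delta\lambda-\Delta\hat\xi},\qquad\text{so that}\quad\gamma^\dagger gg_*=(\gamma gg_*)'\ \text{ on }\cD,
\end{equation}
and the pair functions
\[
a=\frac{\gamma^\dagger-\gamma}\eps+\varphi\,n\cdot(\nabla_v\lambda-\nabla_v\lambda_*),\qquad
a_0=\bar\nu\,[\dd S-2\xi]+\varphi\,\frac{w_*-w}{\theta(\bar x)},\qquad
b=a_0\,\frac{\gamma+\gamma^\dagger}{2\bar\nu}.
\]
The function $a$ will describe the entropy production of a pair. Its leading part $a_0$ is a split symbol, and $a_0'=-a_0$.

\begin{lemma}\label{lem:corrector}
For a suitable $g_1$ there are pair symbols $a_1,b_1$ and a one-particle symbol $\ell$ such that $\tilde a=a_0+\eps a_1$ and $\tilde b=a_0+\eps b_1$ have the following properties.
\begin{enumerate}[(a)]
\item $|a-\tilde a|+|b-\tilde b|\le C\eps^5$ on $\cD$.
\item $\iint\tilde a\,gg_*\,\dd v\,\dd v_*$ and $\iint\tilde b\,gg_*\,\dd v\,\dd v_*$ are $O(\eps^5)$, uniformly in the positions.
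\item $\eps^{-1}\cK\tilde a=D\lambda+\eps^2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(\bar x,y,v,v_*)$. Then $a$ and $b$ are smooth functions of $\eps$ near $0$, and both equal $a_0$ at $\eps=0$, by~\eqref{eq:bracket}. Let $\tilde a$ and $\tilde b$ be their Taylor polynomials of order $5$. The exponents in~\eqref{eq:gamma} consist of $\eps$ times a quadratic polynomial in the velocities and $\eps^2$ times a quartic one. So the coefficient of $\eps^j$ in $\tilde a$ or $\tilde b$ has degree at most $2j+2$. On $\cD$ the remainders are at most $C\eps^6R^{14}\le C\eps^5$. This proves (a).

By~\eqref{eq:gamma}, the functions $(\gamma^\dagger-\gamma)gg_*$ and $b\,gg_*$ change sign under the collision, so their integrals over $\cD$ vanish. The integral of $g\nabla_v\lambda$ over $v$ is negligible, because $\int\nabla_vg\,\dd v=0$. Integrals of polynomials against $gg_*$ outside $\cD$ are negligible too. So (b) follows from (a).

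For (c), write
\[
\frac1\eps\cK\tilde a(x,v)=\frac1\eps\iint K(y)\,\tilde a\bigl(x-\tfrac\eps2y,y,v,v_*\bigr)\,g(x-\eps y,v_*)\,\dd y\,\dd v_* .
\]
By~\eqref{eq:gmom}, replacing $g$ by $M+\eps^2g_1M$ changes this by $\eps^3$ times a symbol. The substitution $(\eps,y)\mapsto(-\eps,-y)$ leaves the positions and the collision unchanged, and reverses the sign of $a$ and $\tilde a$. After the replacement, the integral is therefore a smooth odd function of $\eps$. It follows that
\[
\eps^{-1}\cK\tilde a=\ell_0+\cC g_1+\eps^2\cdot(\text{a symbol}),\qquad
\cC g_1=\nu(\rho,\theta)\iint K(y)\,\Delta_0g_1\,M(x,v_*)\,\dd y\,\dd v_* .
\]
Here $\Delta_0$ is $\Delta$ with both particles placed at $x$, and $\ell_0$ is the limit for $g_1=0$, a polynomial in $v$ of degree at most $4$. It remains to solve
\begin{equation}\label{eq:cell}
\cC g_1=D\log M-\ell_0 .
\end{equation}

The linearised collision operator $\cC$ maps the polynomials of degree at most $4$ into themselves. It is symmetric in $L^2(M\,\dd v)$, and its quadratic form is a negative multiple of $\int K(\Delta_0g_1)^2MM_*$. Its kernel thus consists of the collision invariants, which are spanned by $1$, $v$ and $|v|^2$; see~\cite[Ch.~3]{CIP94}. In the variable $(v-u)/\sqrt\theta$ it is $\rho\,\nu(\rho,\theta)$ times a fixed matrix. So~\eqref{eq:cell} has a smooth solution orthogonal to the kernel, provided that its right-hand side is orthogonal to the kernel.

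To verify this, test the definition of $\ell_0$ with $M\hat\zeta$. For $g_1=0$ we have $\gamma^\dagger MM_*=(\gamma MM_*)'$. Changing variables in the collision term and integrating by parts in the force term gives
\begin{align*}
\iint\ell_0M\hat\zeta
&=\lim_{\eps\to0}\Bigl(\frac1{2\eps^2}\iint K_\eps\,\gamma\,\Delta\hat\zeta\,MM_*-\iint M\,(\nabla\Phi_\eps*\rho)\cdot\nabla_v\hat\zeta\Bigr)\\
&=\ip{\partial_\xi\cH_2(z,\xi)}\zeta-\bar\Phi\iint M\,\nabla\rho\cdot\nabla_v\hat\zeta,
\end{align*}
by Lemma~\ref{lem:Ham}. Together with~\eqref{eq:LdE} and~\eqref{eq:forced}, this shows that
\[
\iint(D\log M-\ell_0)M\hat\zeta=\ip{\dot z-L\dd E-\partial_\xi\cH_2(z,\xi)}\zeta=0
\]
for all $\zeta$. This is the required orthogonality at every $(t,x)$.
\end{proof}

\subsection{The weights}

We set
\[
\eta=\pi-g,\qquad \cF=\|\eta\|_2^2+\eps^4,\qquad \omega_{ij}=\nu_{ij}/\bar\nu-1 .
\]
The dangerous part of the entropy production is $\eps^{-1}\cB[a_0](\eta)$. Since $a_0$ is split, each of its terms contains the density fluctuation $\eta^0$ as a factor. The following weights remove that factor.

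\begin{lemma}\label{lem:weights}
There are $r_0>0$ and a real trigonometric polynomial $h=\Pi_0h$, depending measurably on $t$ and on the positions only, with the following properties. Put $q=1+h$ and $\tilde\eta=q\pi-g$, and assume that
\begin{equation}\label{eq:hyp}
\max_i|v_i|\le2R,\qquad\|\eta\|_\infty\le r_0 .
\end{equation}
Then $\|h\|_{L^2}\le C\|\eta\|_2$. Moreover, for every one-particle symbol $\ell$ and pair symbol $\mathfrak p$:
\begin{enumerate}[(a)]
\item $|\ip\ell\eta|+|\ip\ell{\tilde\eta}|\le C\cF^{1/2}$ and $|\cB[\mathfrak p](\eta)|+|\cB[\mathfrak p](\tilde\eta)|\le C\cF$.
\item If $\mathfrak p$ is split, then $\cB[\mathfrak p](\tilde\eta)$ is negligible.
\item If $\int\ell g\,\dd v=O(\eps^4)$ uniformly in $x$, then $|\ip\ell{h\pi}|\le C\cF$.
\item $|\omega_{ij}|\le C(\|\eta\|_\infty+\eps^2)$, and with $W=(1+|v|^4)(1+|v_*|^4)$,
\[
\cB[W](\pi)\le C,\qquad \cB\bigl[\bigl((qq_*-1)^2+\omega^2\bigr)W\bigr](\pi)\le C\cF .
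\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f=(\Pi\eta^0)/g^0$, and recall that $g^0$ is uniformly smooth and positive. By the theorem of M.~Riesz, the square Fourier projections $\Pi_0$ are uniformly bounded on $L^4$. If $\|\Pi\eta^0\|_{L^\infty}\le r_0$ and $r_0$ is small, a Neumann series therefore solves
\begin{equation}\label{eq:h}
h+\Pi_0(fh)=-\Pi_0f,\qquad\text{with}\quad\|h\|_{L^p}\le C\|\Pi\eta^0\|_{L^p}\ \text{ for }p=2,4 .
\end{equation}
For all other positions we set $h=0$. Now assume~\eqref{eq:hyp}. Then $\int(h^2+h^4)\le C\|\eta\|_2^2$, the functions $\Pi\pi^\alpha$ are bounded for $|\alpha|\le12$, and all measures below have total variation at most $\eps^{-C}$. We also use that a uniformly smooth function differs negligibly from its image under $\Pi_0$.

\emph{Proof of (a).} We have $\Pi_0\tilde\eta^\alpha=\Pi_0\eta^\alpha+\Pi_0(h\,\Pi\pi^\alpha)$, so $\|\Pi_0\tilde\eta^\alpha\|_{L^2}\le C\|\eta\|_2$. The first bound follows by applying $\Pi_0$ to the coefficients of $\ell$. The second follows from Lemma~\ref{lem:Fourier}(b).

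\emph{Proof of (b).} Since $\tilde\eta^0/g^0=h+q\eta^0/g^0$, equation~\eqref{eq:h} gives
\[
\Pi_0(\tilde\eta^0/g^0)=\Pi_0\bigl(q\,(\eta^0-\Pi\eta^0)/g^0\bigr).
\]
The right-hand side vanishes if $1/g^0$ is replaced by $\Pi_0(1/g^0)$, so it is negligible. If $\mathfrak p$ is split, each term of $\cB[\mathfrak p](\tilde\eta)$ has $\tilde\eta^0$ as one of its two measures. We absorb $g^0$ into the coefficient and apply Lemma~\ref{lem:Fourier}(b) to $\tilde\eta^0/g^0$.

\emph{Proof of (c).} We have $\ip\ell{h\pi}=\ip{h\ell}\eta+O(\eps^4)$. After applying $\Pi_0$ to the coefficients of $\ell$, the function $h\ell$ has frequencies at most $\Lambda/2$. So $|\ip{h\ell}\eta|\le C\|h\|_{L^2}\|\eta\|_2$ up to a negligible error.

\emph{Proof of (d).} Let $\varpi$ be the spatial marginal of $(1+|v|^4)\pi$. The function $\Pi\varpi$ is bounded. By Lemma~\ref{lem:Fourier}(a), so is $\tilde J_\eps*\varpi$ for each $\tilde J\in C_c^\infty$. This gives $\cB[W](\pi)\le C$. Next, $(qq_*-1)^2\le3(h^2+h^4+h_*^2+h_*^4)$, and $h^4$ has frequencies at most $\Lambda$. Hence
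\[
\cB[(qq_*-1)^2W](\pi)\le C\int(h^2+h^4)\,\dd\varpi=C\int(h^2+h^4)\,\Pi\varpi\,\dd x\le C\cF .
\]
Finally, $J$ is even, so $J_\eps*g^\alpha=M^\alpha+O(\eps^2)$. For small $r_0$, Lemma~\ref{lem:Fourier}(a) and the Lipschitz continuity of $z\mapsto\nu(\rho,\theta)$ near the path give
\[
|\omega_{ij}|\le C\sum_{|\alpha|\le2}|J_\eps*\Pi\eta^\alpha|(\bar x)+C\eps^2 .
\]
By Jensen's inequality, $|J_\eps*\Pi\eta^\alpha|^2(\bar x)\le(\tilde J_\eps*|\Pi\eta^\alpha|^2)(x_i)$ for a suitable wider even function $\tilde J\ge0$ in $C_c^\infty$. Therefore
\[
\cB[\omega^2W](\pi)\le C\sum_{|\alpha|\le2}\int|\Pi\eta^\alpha|^2\,(\tilde J_\eps*\varpi)\,\dd x+C\eps^4\le C\cF.\qedhere
\]
\end{proof}

The next estimate is the core of the argument. Its right-hand side contains no negative power of $\eps$.

\begin{proposition}\label{prop:key}
If~\eqref{eq:hyp} holds and $\|h\|_{L^\infty}\le1$, then
\[
\Bigl|\frac1{2\eps}\cB\bigl[a+(qq_*-1)b\bigr](\pi)-\ip{D\lambda}\pi\Bigr|\le C\cF .
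\]
\end{proposition}

\begin{proof}
All pairs lie in $\cD$, so by Lemmas~\ref{lem:corrector}(a) and~\ref{lem:weights}(d) we may replace $a,b$ by $\tilde a,\tilde b$ at a cost $O(\eps^4)$. With $\mathfrak p=b_1-a_1$ we have
\begin{equation}\label{eq:twoterms}
\frac1{2\eps}\cB\bigl[\tilde a+(qq_*-1)\tilde b\bigr](\pi)=\frac1{2\eps}\cB[\tilde a](q\pi)+\frac12\bigl(\cB[\mathfrak p](q\pi)-\cB[\mathfrak p](\pi)\bigr).
\end{equation}
Expanding around $g$, the second term becomes
\[
\ip{\cK\mathfrak p}{h\pi}+\tfrac12\cB[\mathfrak p](\tilde\eta)-\tfrac12\cB[\mathfrak p](\eta).
\]
Lemma~\ref{lem:corrector}(b) gives $\int(\cK\mathfrak p)g\,\dd v=O(\eps^4)$, so this is $O(\cF)$ by Lemma~\ref{lem:weights}(a),(c). The first term of~\eqref{eq:twoterms} equals
\[
\ip{\eps^{-1}\cK\tilde a}{\pi}+\ip{\eps^{-1}\cK\tilde a}{h\pi}-\frac1{2\eps}\cB[\tilde a](g)+\frac1{2\eps}\cB[a_0](\tilde\eta)+\frac12\cB[a_1](\tilde\eta).
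\]
By Lemma~\ref{lem:corrector}(b),(c), $\eps^{-1}\cK\tilde a$ is a symbol whose integral against $g\,\dd v$ is $O(\eps^4)$. So the second summand is $O(\cF)$ by Lemma~\ref{lem:weights}(c), and the third is $O(\eps^4)$. The fourth is negligible by Lemma~\ref{lem:weights}(b), and the fifth is $O(\cF)$. We are left with
\[
\ip{\eps^{-1}\cK\tilde a-D\lambda}\pi=\eps^2\ip\ell\eta+\eps^{-1}\cB[\tilde a](g)-\ip{D\lambda}g .
\]
Here $|\eps^2\ip\ell\eta|\le C\eps^2\cF^{1/2}\le C\cF$ and $\eps^{-1}\cB[\tilde a](g)=O(\eps^4)$. The last term differs negligibly from $\iint Dg=0$.
\end{proof}

\section{From the particle system to the macroscopic dynamics}\label{sec:LLN}

Let $\cA^\xi$ be the generator obtained from~\eqref{eq:gen} by replacing $\nu_{ij}$ with
\[
\Gamma_{ij}=\nu_{ij}\exp(\one_{\cD}\,\Delta\hat\xi),
\]
and let $\PR^\xi$ be the law of the corresponding process, with the same initial condition as $\PR$. The rates $\Gamma_{ij}$ lie between two positive constants. Put $\sigma=\Lambda^{-d/2}R^{-12}$, so that $\sigma^2=\eps^{d+(d+24)\delta}$. Our choice of $\delta$ gives
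\begin{equation}\label{eq:scales}
\Lambda^d+N\eps^4\le N^{-c}\cdot N\sigma^2 .
\end{equation}
This is where the assumptions $\beta<1/(2d)$ and $d\le3$ are needed.

\begin{proposition}\label{prop:tilted}
With $\PR^\xi$-probability at least $1-N^{-c}$, we have $\max_i|v_i(t)|\le2R$ and $\|\eta_t\|_2\le2\sigma$ for all $t\in[0,T]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:LLN}]
A solution of~\eqref{eq:NSF} is admissible with $\xi=0$, so $\PR^\xi=\PR$. On the event of Proposition~\ref{prop:tilted}, \eqref{eq:norms} and~\eqref{eq:gmom} give $\|\pi_t-M\|_\infty\le C(R^{-12}+\eps^2)$. By Lemma~\ref{lem:Fourier}(a), $|z^N-z|$ satisfies the same bound.
\end{proof}

We prepare the proof of the proposition with three lemmas. Define the bad sets and the good set by
\[
B^1=\{\max_i|v_i|>R\},\qquad B^2_t=\{\|\eta_t\|_2>\sigma\}\setminus B^1,\qquad G_t=(B^1\cup B^2_t)^c .
\]
Let $\psi_t=g_t^{\otimes N}$.

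\begin{lemma}\label{lem:conc}
We have $\psi_t(B^1)\le e^{-cR^2}$, $\ \psi_t(B_t^2)\le e^{-cN\sigma^2}$ and $\int_{G_t}e^{cN\|\eta\|_2^2}\psi_t\le e^{C\Lambda^d}$.
\end{lemma}

\begin{proof}
The first bound follows from $g\le CM$. The norm $\|\eta\|_2$ is the supremum of $\ip\phi\eta$ over the real functions $\phi=\sum_{|\alpha|\le12}\phi_\alpha(x)v^\alpha$ with $\phi_\alpha=\Pi\phi_\alpha$ and $\sum\|\phi_\alpha\|_{L^2}^2=1$. These form a sphere of dimension at most $C\Lambda^d$. So the supremum is at most twice the maximum over a net of $e^{C\Lambda^d}$ functions. For each of them, $\phi\one_{|v|\le R}$ is bounded by $C/\sigma$ and has variance at most $C$ under $g$, and its mean differs negligibly from $\ip\phi g$. Bernstein's inequality gives
\[
\psi_t\bigl(\{\|\eta\|_2>s\}\setminus B^1\bigr)\le\exp(C\Lambda^d-cNs^2)\qquad\text{for }N^{-1/2}\le s\le\sigma .
\]
The second bound is the case $s=\sigma$, in view of~\eqref{eq:scales}. The third follows by integration in $s$, with a smaller $c$.
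\end{proof}

We now kill the process $\PR^\xi$ at rate $V=N^{C_1}$ whenever it is outside $G_t$, where $C_1$ is a sufficiently large constant. Let $f_t$ be the sub-probability density of the killed process. For fixed $N$ the rates are bounded, the Hamiltonian flow preserves volume, and $H_N$ is conserved. Hence $f_t$ lies between two Gaussian functions of the velocities. It is also Lipschitz in time along the flow, with a Gaussian bound on the derivative. This justifies the differentiations below, for almost every $t$.

\begin{lemma}\label{lem:entropy}
We have $\int_0^TVf_t(B^2_t)\,\dd t\le CN^{-c}$.
\end{lemma}

\begin{proof}
\emph{Step 1: an entropy inequality with a free control.} Put $F=f_t/\psi_t$ and $\Ent(t)=\int(F\log F-F+1)\psi_t\ge0$. Then $\Ent(0)=N\iint M\log(M/g)\le CN\eps^4$.

The collisions of the pair $(i,j)$ contribute $(N\eps^2)^{-1}\int K_\eps\Gamma f_t\log(F'/F)$ to the derivative of $\Ent$. Let $s=s_{ij}$ be any function with $s'=-s$. We use $\log(F'/F)\le s-1+e^{-s}F'/F$, and change variables by the collision in the last term. This gives
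\[
\int K_\eps\Gamma f_t\log\frac{F'}F\le\int K_\eps f_t\,Q,\qquad Q=\Gamma(s-1)+\Gamma'e^{s+\Delta\log g}.
\]
The Hamiltonian flow preserves $\int f_t\log f_t$, and $\nabla\Phi_\eps=\eps^{-1}K_\eps\varphi\,n$. Therefore
\begin{equation}\label{eq:dEnt}
\frac{\dd}{\dd t}\Ent\le N\int Yf_t-V\int_{G_t^c}f_t\log F,
\end{equation}
where
\[
Y=\frac1{2\eps}\cB\bigl[\eps^{-1}Q+\varphi\,n\cdot(\nabla_v\log g-\nabla_v\log g_*)\bigr](\pi)-\ip{D\log g}\pi .
\]

\emph{Step 2: the choice of the control.} For a pair outside $\cD$ we take $s=-\Delta\log g$, so that $Q=\nu_{ij}s$. For a pair in $\cD$ we take
\[
s=\frac1{1+\omega}\Bigl(\eps\,(qq_*-1)\,\frac{a_0}{2\bar\nu}\,\one_{\|h\|_{L^\infty}\le1}-\omega\,\frac{\gamma^\dagger-\gamma}{\gamma^\dagger+\gamma}\Bigr).
\]
The collision does not change $h$ or $\omega$. It reverses the sign of $a_0$ and of the last fraction, which equals $\tanh(\frac12\Delta\lambda-\Delta\hat\xi)$. So $s'=-s$. On $\cD$ we also have $|s|\le C\eps R^2$ and
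\[
Q=(1+\omega)\bigl(\gamma(s-1)+\gamma^\dagger e^s\bigr)=(1+\omega)\bigl(\gamma^\dagger-\gamma+(\gamma+\gamma^\dagger)s\bigr)+O(s^2).
\]

On $G_t$ all pairs lie in $\cD$, and $\|\eta\|_\infty+\|h\|_{L^\infty}\le C\Lambda^{d/2}\sigma\to0$. There we obtain
\[
Q=\gamma^\dagger-\gamma+\eps(qq_*-1)b+O(s^2),\qquad s^2\le C\eps^2\bigl((qq_*-1)^2+\omega^2\bigr)W .
\]
Proposition~\ref{prop:key} and Lemma~\ref{lem:weights}(d) show that $Y\le C\cF$ on $G_t$. Apply Young's inequality $FU\le F\log F-F+e^U$ with $U=cN\|\eta\|_2^2-C\Lambda^d$. By Lemma~\ref{lem:conc},
\begin{equation}\label{eq:good}
N\int_{G_t}Yf_t\le C\bigl(\Ent+\Lambda^d+N\eps^4\bigr).
\end{equation}

\emph{Step 3: the bad sets.} For every configuration, $|Y|\le N^C(1+\sum_i|v_i|^2)^2$. Conservation of $H_N$ gives $\sum_i|v_i(t)|^2\le\sum_i|v_i(0)|^2+CN\eps^{-d}$, and the initial velocities have Gaussian tails. So the configurations with $\sum_i|v_i|^2>N^2$ contribute negligibly, and
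\[
N\int_{G_t^c}Yf_t\le N^{C_0}f_t(G^c_t)+1
\]
for a constant $C_0$ that does not depend on $C_1$. We take $C_1\ge C_0$.

If a set $B$ has $\psi_t(B)\le e^{-2A}$, then $F\log F\ge AF-e^A$ gives $\int_Bf_t\log F\ge Af_t(B)-e^{-A}$. We use this for $B^1$ with $A=cR^2$ and for $B_t^2$ with $A=cN\sigma^2$. In both cases $A\ge2$ and $Ve^{-A}$ is negligible. Together with~\eqref{eq:dEnt} and~\eqref{eq:good} this yields
\[
\frac{\dd}{\dd t}\Ent+cN\sigma^2\,Vf_t(B_t^2)\le C\bigl(\Ent+\Lambda^d+N\eps^4\bigr).
\]
Gronwall's lemma and~\eqref{eq:scales} complete the proof.
\end{proof}

A single fast particle costs too little entropy to be excluded in this way. For $B^1$ we use a moment estimate of Povzner type.

\begin{lemma}\label{lem:moments}
We have $\int_0^TVf_t(B^1)\,\dd t\le N^{-1}$.
\end{lemma}

\begin{proof}
Let $p\ge4$ be even and put $m_p=1+\frac1N\sum_i|v_i|^p$. Let $\varkappa(v,n)=2\cos^2\vartheta\sin^2\vartheta$, where $\vartheta$ is the angle between $v$ and $n$. Then $\cos^p\vartheta+\sin^p\vartheta\le1-\varkappa$. Since $|v'|^2=(|v|^2-w^2)+w_*^2$ and $|v_*'|^2=(|v_*|^2-w_*^2)+w^2$, the binomial formula gives
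\[
\Delta|v|^p\le-\varkappa(v,n)|v|^p-\varkappa(v_*,n)|v_*|^p+C_p\bigl(|v|^{p-2}|v_*|^2+|v|^2|v_*|^{p-2}\bigr).
\]
For $v\neq0$, the kernels $K(y)\varkappa(v,y/|y|)$ form a bounded subset of $C_c^\infty$ and have a common positive integral. On $G_t$ we have $\|\eta\|_\infty\to0$, so Lemma~\ref{lem:Fourier}(a) gives, for each $i$,
\[
\frac1N\sum_jK_\eps(x_i-x_j)\varkappa(v_i,n_{ij})|v_i|^p\ge c|v_i|^p,\qquad \frac1N\sum_jK_\eps(x_i-x_j)(1+|v_j|^2)\le C .
\]
In particular the force on each particle is at most $C/\eps$. On $G_t$ we conclude that
\[
\cA^\xi m_p\le\frac1{N\eps^2}\sum_i\bigl(-c|v_i|^p+C_p|v_i|^{p-2}+C_p\eps|v_i|^{p-1}\bigr)\le C_p\eps^{-2}.
\]
For every configuration, the forces and the total collision rate are at most $N^C$, with $C$ independent of $p$. So $\cA^\xi m_p\le C_pN^Cm_p\le\frac12Vm_p$ for large $N$, and hence
\[
\frac{\dd}{\dd t}\int m_pf_t\le C_p\eps^{-2}-\frac V2\int_{G_t^c}m_pf_t .
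\]
On $B^1$ we have $m_p\ge R^p/N$. Integrating in time gives $\int_0^TVf_t(B^1)\,\dd t\le C_pN\eps^{-2}R^{-p}$, and we choose $p$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tilted}]
Let $t_{\rm bad}$ be the total time that the process without killing spends outside $G_t$. By Lemmas~\ref{lem:entropy} and~\ref{lem:moments},
\[
\mathbb E^\xi\bigl[1-e^{-Vt_{\rm bad}}\bigr]=\int_0^TVf_t(G_t^c)\,\dd t\le CN^{-c}.
\]
So $t_{\rm bad}<1/V$ except with probability $CN^{-c}$. The probability that two collisions occur within time $2/V$ of each other is at most $N^C/V$, which is at most $1/N$ if $C_1$ is large.

Outside these two exceptional events, each $t$ lies within $2/V$ of a time at which the configuration is good, and at most one collision occurs in between. Over such an interval, the flow and the motion of $g$ change the velocities and $\|\eta\|_2$ by at most $N^C/V$. One collision increases the largest speed by at most a factor $\sqrt2$. It changes $\|\eta\|_2$ by at most $C\Lambda^{d/2}R^{12}/N=C/(N\sigma)$, which is $o(\sigma)$ by~\eqref{eq:scales}. The proposition follows, after decreasing $c$.
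\end{proof}

\section{GENERIC from the large deviations}\label{sec:LD}

\begin{proof}[Proof of Theorem~\ref{thm:LD}]
Let $0<r\le r_0/2$, and take $N$ large depending on $r$. Constants do not depend on $r$. On $U_r=U_r(z)$, hypothesis~\eqref{eq:hyp} holds at all times, all pairs lie in $\cD$, and $\cF\le Cr^2$.

\medskip
\emph{Step 1: the change of measure.} On $U_r$, Girsanov's formula for jump processes reads
\[
\frac1N\log\frac{\dd\PR^\xi}{\dd\PR}=\frac1N\sum_{\text{collisions}}\Delta\hat\xi-\int_0^T\frac1{2\eps^2}\cB\bigl[\nu_{ij}(e^{\Delta\hat\xi}-1)\bigr](\pi)\,\dd t .
\]
We eliminate the sum over collisions by means of the balance equation for $\ip{\hat\xi}{\pi_t}$, and find
\begin{equation}\label{eq:Girsanov}
\frac1N\log\frac{\dd\PR^\xi}{\dd\PR}=\ip{\hat\xi}\pi\Big|_0^T-\int_0^T\Bigl(\ip{D\hat\xi}\pi+\frac1{2\eps}\cB[\mathfrak e](\pi)\Bigr)\dd t,
\end{equation}
where
\[
\mathfrak e=\nu_{ij}\,\frac{e^{\Delta\hat\xi}-1}\eps-\varphi\,n\cdot(\nabla_v\hat\xi-\nabla_v\hat\xi_*).
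\]
Let $\mathfrak e_0+\eps\mathfrak e_1$ be the first-order Taylor polynomial in $\eps$ of this expression, with $\bar\nu$ in place of $\nu_{ij}$. Both coefficients are pair symbols, and
\[
\mathfrak e_0=\bar\nu\,[\xi]+\varphi\,\xi_k(\bar x)(w_*-w)
\]
is split, is odd in $y$, and satisfies $\mathfrak e_0'=-\mathfrak e_0$. For every configuration, define
\[
\tau=\one_\cD\bigl((1-qq_*)\mathfrak e_0+\omega\bar\nu\,[\xi]\bigr),\qquad \cX=\int_0^T\frac1{2\eps}\cB[\tau](\pi)\,\dd t .
\]
Then $\tau'=-\tau$. On $U_r$, Lemma~\ref{lem:weights}(d) gives
\begin{equation}\label{eq:tau}
\mathfrak e=qq_*\mathfrak e_0+\eps\mathfrak e_1+\tau+O(\eps rW+\eps^2R^6),\qquad \cB[\tau^2](\pi)\le C\cF .
\end{equation}

Since $\mathfrak e_0$ is odd in $y$, the function $\eps^{-1}\cK\mathfrak e_0$ is a symbol. So Lemma~\ref{lem:weights}(a),(b) yields
\[
\frac1{2\eps}\cB[\mathfrak e_0](q\pi)-\frac1{2\eps}\cB[\mathfrak e_0](g)=\ip{\eps^{-1}\cK\mathfrak e_0}{\tilde\eta}+\frac1{2\eps}\cB[\mathfrak e_0](\tilde\eta)=O(r),
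\]
and in the same way $\cB[\mathfrak e_1](\pi)=\cB[\mathfrak e_1](g)+O(r)$. By~\eqref{eq:gmom} we may then replace $g$ by $M$ at a cost $O(\eps)$. Moreover,
\[
\frac1{2\eps}\cB[\mathfrak e_0+\eps\mathfrak e_1](M)=\cH_2^\eps(z,\xi)-\iint M\,(\nabla\Phi_\eps*\rho)\cdot\nabla_v\hat\xi+O(\eps).
\]
In the linear terms of~\eqref{eq:Girsanov} we replace $\pi$ by $M$ at a cost $O(r)$. Using Lemma~\ref{lem:Ham}, \eqref{eq:LdE} and~\eqref{eq:I}, we arrive at
\begin{equation}\label{eq:density}
\Bigl|\frac1N\log\frac{\dd\PR^\xi}{\dd\PR}-I(z)+\cX\Bigr|\le Cr\qquad\text{on }U_r .
\end{equation}

\medskip
\emph{Step 2: the lower bound.} The event of Proposition~\ref{prop:tilted} is contained in $U_r$ and has $\PR^\xi$-probability at least $\frac12$. On it, \eqref{eq:tau} and the Cauchy--Schwarz inequality give $|\cX|\le C\eps^{-1}(\sigma+\eps^2)$. This tends to zero, because $\sigma\le\eps^{1+\delta}$. By~\eqref{eq:density},
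\[
\PR(U_r)\ge\tfrac12e^{-N(I(z)+Cr)} .
\]

\medskip
\emph{Step 3: the upper bound.} We first show that $\cX$ is small on $U_r$ with overwhelming probability. Define the potential
\[
\Omega=\frac1N\sum_{i<j}K_\eps(x_i-x_j)\Bigl(\frac{\tau_{ij}}{r\eps}-\frac{\tau_{ij}^2}{2r^2\nu_{ij}}\Bigr),
\]
which is bounded for fixed $N$. Let $\phi$ solve $\partial_t\phi=\cA^*\phi+\Omega\phi$ with $\phi_0=M_{z(0)}^{\otimes N}$, where the adjoint is taken with respect to Lebesgue measure. Since $\tau'=-\tau$ and $\nu_{ij}'=\nu_{ij}$, each pair satisfies
\[
\int K_\eps\frac{\tau\phi^2}{r\eps}=\int K_\eps\frac{\tau(\phi-\phi')(\phi+\phi')}{2r\eps}
\le\int K_\eps\Bigl(\frac{\nu_{ij}(\phi-\phi')^2}{2\eps^2}+\frac{\tau^2\phi^2}{2r^2\nu_{ij}}\Bigr).
\]
Thus $\int\Omega\phi^2$ is at most the Dirichlet form of the collisions. The Hamiltonian part of $\cA$ is antisymmetric, so $\|\phi_T\|_{L^2}\le\|\phi_0\|_{L^2}\le C^N$.

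On $U_r$ the final configuration lies in $\{\sum_i|v_i|^2\le CN\}$, a set of volume at most $C^N$. The Feynman--Kac formula and the Cauchy--Schwarz inequality give
\[
\mathbb E\Bigl[\one_{U_r}\exp\int_0^T\Omega\,\dd t\Bigr]\le C^N .
\]
By~\eqref{eq:tau} we have $\int_0^T\Omega\,\dd t\ge N(\cX/r-C)$ on $U_r$. Hence $\PR(U_r\cap\{\cX>\sqrt r\})\le e^{N(C-1/\sqrt r)}$. On the rest of $U_r$ we use~\eqref{eq:density}, and obtain
\[
\PR(U_r)\le e^{-N(I(z)-\sqrt r-Cr)}+e^{N(C-1/\sqrt r)} .
\]
Letting $N\to\infty$ and then $r\downarrow0$ in Steps 2 and 3 proves the theorem.
\end{proof}

\section{Conclusion}

For a closed system of Newtonian particles with reversible collisions we have proved both steps of the passage from microscopic dynamics to GENERIC. The empirical fields converge to a solution of the compressible Navier--Stokes--Fourier equations (Theorem~\ref{thm:LLN}), and the cost of a smooth deviation is the GENERIC action (Theorem~\ref{thm:LD}). The reversibility of the collisions enters twice. It gives the fluctuation symmetry of the limit, and it allows the re-weighting that makes the limit provable.

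Two questions remain open. The first is the range $1/(2d)\le\beta<1/d$. There our bound on the total relative entropy exceeds the cost of emptying one interaction region, so a local estimate would be needed. The second is the rate function in the weak topology. Theorem~\ref{thm:LD} bounds it from above by $I$ at admissible paths. It does not exclude that thin layers of vacuum or very fast particles realise the same path more cheaply.

\appendix
\section{The Jacobi identity in Proposition~\ref{prop:GENERIC}}\label{app}

Use $(\rho,m,s)$ as coordinates, where $s=\int M_z\log M_z\,\dd v$. For smooth functions $\phi,\chi$ and a vector field $Y$ on $\bT^d$, consider the linear functional
\[
F_{(\phi,Y,\chi)}=\int(\phi\rho+Y\cdot m+\chi s),\qquad \widehat{\dd F}=\phi+Y\cdot v+\chi(1+\log M_z).
\]
For any cotangent vector $\zeta$, integration by parts gives
\[
\iint M_z\{\chi(1+\log M_z),\hat\zeta\}=\iint M_z\log M_z\;\nabla\chi\cdot\nabla_v\hat\zeta .
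\]
This equals $\int s\,Y\cdot\nabla\chi$ if $\hat\zeta=\phi+Y\cdot v$. It vanishes if $\hat\zeta=\tilde\chi(1+\log M_z)$, because the integrand is then odd in $v-u$. Computing the remaining terms directly, we find $\ip{L\dd F_2}{\dd F_1}=F_{(\phi,Y,\chi)}$ with
\[
\phi=Y_2\cdot\nabla\phi_1-Y_1\cdot\nabla\phi_2,\qquad
Y=Y_2\cdot\nabla Y_1-Y_1\cdot\nabla Y_2,\qquad
\chi=Y_2\cdot\nabla\chi_1-Y_1\cdot\nabla\chi_2 .
\]
Up to sign, this is the Lie bracket of the semidirect product of the vector fields with two copies of the functions. So the Jacobi identity holds for these linear functionals. The Jacobi expression of an antisymmetric bracket depends only on the first derivatives of its three arguments, and the identity therefore holds in general. The bracket is the one of Morrison and Greene~\cite{MG80}.

\end{document}
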